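\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\pf}{\smallskip\noindent\emph{Proof.} }

\title{Blow-up from smooth data for the generalized Constantin--Lax--Majda equation in the whole range $1<a<3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $1\le a<3/2$ and consider the generalized Constantin--Lax--Majda equation $w_t+auw_x=u_xw$, $u_x=Hw$, on the real line. We construct a compactly supported, expanding self-similar profile in $H^1$ and prove that it is the blow-up profile of solutions with odd $C_c^\infty$ data. Smooth blow-up was known for $a\le1$ and on a small interval to the left of $3/2$. It therefore occurs for every $a<3/2$.

The linearization at the profile has two indicial lines, one from the origin and one from the edge of the support. When both lie in the left half-plane, the profile attracts smooth data after finitely many parameters are adjusted. We obtain profiles with this property by continuation from the De Gregorio case for $a\le5/4$, and from an invariant class of Pick type for $5/4<a<3/2$. For a class of signed data containing our blow-up data, we also extend global regularity from $a\ge2$ to $a\ge5/3$. No step is computer-assisted.
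\end{abstract}

\section{Introduction}

\subsection{The gCLM equation with strong advection}

The generalized Constantin--Lax--Majda (gCLM) equation
\[
w_t+a\,u\,w_x=u_xw,\qquad u_x=Hw=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{w(r,t)}{x-r}\,dr, \tag{1.1}
\]
is a model of the Euler vorticity equation in which $a$ weighs transport against stretching. It was introduced by Okamoto, Sakajo, and Wunsch [3] and contains the models of [1] ($a=0$) and [2] ($a=1$). We work on the line, with $w$ odd and $u(0,t)=0$. The basic question is for which $a$ a smooth solution can blow up.

For $a\le1$ the answer is known. Earlier results include blow-up for $a<0$ [4], for small $|a|$ [5], and, with computer assistance, for $a=1$ [6]. Huang, Qin, Wang, and Wei [8] constructed self-similar profiles for all $a\le1$. Huang and Li [9] realized them by $C_c^\infty$ data.

Much less is known for $a>1$. The computations of Lushnikov, Silantyev, and Siegel [10] were inconclusive for $1<a\lesssim1.3$ and suggested global existence for larger $a$. Hou, Qin, and Song [11] then perturbed the explicit profile $-y\sqrt{1-y^2}$ at $a=3/2$. They obtained stable blow-up for $3/2-\delta<a<3/2$, with $\delta$ small and unquantified, and decay near the profile for $a$ slightly above $3/2$. They also proved global regularity for $a\ge2$ in the class
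\[
\mathbb G=\{w_0\in C_c^\infty(\R)\text{ odd}:\ w_0\le0\text{ on }(0,\infty),\ \ Hw_0(z)\le0\text{ at every zero }z>0\text{ of }w_0\},
\]
and asked whether a critical value of $a$ separates blow-up from global evolution. To our knowledge, smooth blow-up had not been proved on the rest of $(1,3/2)$.

\subsection{The two endpoint lines of an expanding profile}

Our starting point is the analysis by Xu [13] of collapsing profiles with $0<a<1$. There the Fredholm properties of the linearization are decided by two frozen dilation operators, one at the origin and one at infinity. Each contributes a vertical indicial line. The Hilbert term is not compact, but it moves neither line.

An expanding profile supported in $[-1,1]$ also has two ends. Its rescaled velocity $v$ has a source at $0$ and a sink at $1$, where the profile vanishes with some exponent $p$. We use the norm $\|\varphi'/y\|_{L^2}$, which has the scaling of Xu's $H^2$ norm at the origin and is the $H^1$ norm at the edge. The two lines are then $\operatorname{Re}\lambda=\lambda_0$ and $\operatorname{Re}\lambda=\lambda_1$, where
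\[
\lambda_0=-\tfrac12v'(0),\qquad \lambda_1=-\bigl(p-\tfrac12\bigr)|v'(1)|. \tag{1.2}
\]
So we need a profile satisfying two strict inequalities: $p>1/2$, and growth of the amplitude. Both become equalities for the explicit profile at $a=3/2$, so estimates reaching this value must be sharp. The convex class of [8] is not available, because it forces $p\ge1$, whereas $p<1$ when $a>1$.

\subsection{Aim of the paper}

\begin{quote}
\textbf{Main result (overview).} For every $1\le a<3/2$ there are data in $\mathbb G$ whose solutions of (1.1) blow up at a finite time $T$. For a nonzero compactly supported $\Omega\in H^1(\R)$ and a length $\ell(t)\to\infty$,
\[
(T-t)\,w(\ell(t)\,\cdot\,,t)\longrightarrow\Omega\quad\text{in }H^1(\R).
\]
For $a\ge5/3$ every datum in $\mathbb G$ has a global smooth solution.
\end{quote}

The precise statement is Theorem 7.1. The interval $3/2\le a<5/3$ is not settled here.

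\subsection{Layers of the argument}

\noindent\textbf{(I) From a fixed profile to smooth blow-up.} Sections 3 and 4 bound the essential growth of the linearized flow by $\max(\lambda_0,\lambda_1)$ and then select smooth data. The scheme, a dissipative-plus-compact splitting followed by a Brouwer argument, is established [14] and was used for gCLM in [9,12]. We give a version that needs only $H^1$ regularity at the edge.

\head{(II) Actual profiles.} Sections 5 and 6 contain the main new work. Both use the integrated profile equation of [8]. Section 5 continues a topological degree from $a=1$, where the problem is linear [7], and uses a moment identity from [8]. Section 6 continues the profile to a slit plane and controls its argument along the cut. Invariant classes of Pick functions go back to Epstein's work on the Feigenbaum equation [15].

\head{(III) Global regularity.} Appendix A follows the strategy of [11,12], which combines moment bounds with Lagrangian convexity; see also [16,17]. The value $5/3$ comes from the pair of moments that we interpolate.

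\section{Setting and realization}

\subsection{The odd sector and the rescaled equation}

For odd $w_0\in C_c^\infty(\R)$, the usual energy method gives a unique maximal solution on an interval $[0,T)$. It is odd, belongs to $C([0,T);H^m)$ for every $m$, and depends continuously on $w_0$. Its support moves with velocity $au$. The standard estimates
\[
\tfrac{d}{dt}\|w\|_{H^m}\le C_m(\|w\|_\infty+\|Hw\|_\infty)\|w\|_{H^m},\qquad
\|Hw\|_\infty\le C+C\|w\|_\infty\log(2+\|w\|_{H^1})
\]
show that $T<\infty$ only if $\|w\|_\infty$ is unbounded.

Functions on $(0,1)$ are extended oddly to $(-1,1)$ and by zero to $\R$. For such a function $W$ put
\[
U(y)=\frac1\pi\int_0^1W(r)\log\Big|\frac{y+r}{y-r}\Big|\,dr,\qquad U'=-HW,
\]
\[
c_l=-aU(1),\qquad c_w=c_l+(a-1)U'(0),\qquad v=c_ly+aU,\qquad \sigma=c_w+U'. \tag{2.1}
\]
All these quantities are linear in $W$, and
\[
v(0)=v(1)=0,\qquad \sigma-v'=(1-a)\bigl(U'-U'(0)\bigr). \tag{2.2}
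\]

Let $w_0$ be supported in $[-1,1]$ with $w_0'(0)\ne0$. As in [6,11], we freeze the support and the slope at the origin. Define $\ell$ by $\ell_t=au(\ell,t)$, $\ell(0)=1$. Put $A=\ell\,w_x(0,t)/w_0'(0)$, $\tau=\int_0^tA$, and
\[
w(x,t)=-A\,W(x/\ell,\tau).
\]
Since $\partial_tw_x(0,t)=(1-a)u_x(0,t)w_x(0,t)$, equation (1.1) becomes
\[
W_\tau+vW_y=\sigma W,\qquad \ell_\tau=-c_l\,\ell,\qquad A_\tau=-c_wA. \tag{2.3}
\]

\subsection{The fixed-profile hypotheses}

Bars denote the quantities (2.1) of a profile $\bar W$. Sections 3 and 4 use only the following four hypotheses.

\head{(P1) (profile).} $\bar W\in H^1_0(0,1)$ is positive on $(0,1)$, solves $\bar v\bar W'=\bar\sigma\bar W$, and satisfies $\bar W'=\pi/2+O(y)$ at the origin.

\head{(P2) (outgoing transport).} $\bar v\ge c\,y(1-y)$ on $[0,1]$ for some $c>0$.

\head{(P3) (edge line).} $p:=\bar\sigma(1)/\bar v'(1)>1/2$.

\head{(P4) (growth).} $\bar c_w<0$.

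\subsection{The perturbation space}

Let
\[
X=\{\varphi\in H_0^1(0,1):\ \eta:=\varphi'/y\in L^2(0,1)\},\qquad
\|\varphi\|^2=\int_0^1\eta^2e^{-\kappa y}\,dy.
\]
The constant $\kappa$ is fixed in Section 3. Different values give equivalent norms.

\head{Lemma 2.1 (elementary bounds).} Assume (P1) and (P2). Let $U,v,\sigma$ be the quantities (2.1) of $\varphi\in X$.
\begin{enumerate}
\item $U''=-yH\eta$.
\item The maps sending $\varphi$ to $\varphi/y$, $\sigma$, $v'$, $(\sigma-v')/y$, and $m:=v/\bar v$ are bounded from $X$ to $H^1(0,1)$, and hence compact into $C[0,1]$. The same expressions formed from $\bar W$ belong to $H^1(0,1)$.
\item $\|\chi\varphi\|\le C\|\chi\|_{H^1(0,1)}\|\varphi\|$, and $C_c^\infty(0,1)$ is dense in $X$.
\end{enumerate}

\pf Since $\eta$ is odd and compactly supported, $H(y\eta)=yH\eta$. This is item 1.

Hardy's inequality gives $\|\varphi/y^2\|_2\le C\|\eta\|_2$, so $\varphi/y\in H^1$. By item 1 the same argument applies to $U'-U'(0)$, and thus to $\sigma-v'$. Clearly $\sigma,v'\in H^1$. As $v\in H^2$ vanishes at both ends, Hardy's inequality also gives $v/(y(1-y))\in H^1$. These conclusions hold for $\bar W$, which is the sum of an element of $X$ and a smooth odd function. By (P2), $\bar v/(y(1-y))$ is bounded below, so $m\in H^1$.

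The product estimate follows from $(\chi\varphi)'/y=\chi\eta+\chi'\varphi/y$. Density follows by cutting off at both ends, using $\varphi/y^2,\varphi/(1-y)\in L^2$, and mollifying. $\square$

\subsection{Actual profiles and their scalar form}

\head{Proposition 2.2 (profiles for all $1\le a<3/2$).} For every $a\in[1,3/2)$ there is a profile satisfying (P1)--(P4), with $\bar W/y$ decreasing on $(0,1)$.

\medskip
The proof occupies Sections 5 and 6. We set up the common notation here. Put
\[
k=a-1,\qquad \epsilon=\frac{a-1}{a},\qquad c_n=\frac1{(2n+1)(2n+3)}.
\]
Sums run over $n\ge0$. Partial fractions give
\[
\sum c_n=\frac12,\qquad \sum\frac{c_n}{2n+1}=\frac{\pi^2}{16}-\frac14,\qquad \sum\frac{c_n}{2n+3}=\frac34-\frac{\pi^2}{16}. \tag{2.4}
\]

Write $W=\frac\pi2yf$, where $f\in C[0,1]\cap C^1[0,1)$ decreases from $f(0)=1$ to $f(1)=0$. Let $F=1-f$ and $G=U/y$. Then $dF$ is a probability measure and $f(y)=\int\mathbf 1_{y<r}\,dF(r)$. Integrating the kernel of $U$ gives
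\[
G=\int G_r\,dF(r),\qquad G_r(y)=r-y\,h(r/y),\qquad
h(\rho)=\frac\rho2+\frac{1-\rho^2}4\log\Big|\frac{1+\rho}{1-\rho}\Big|. \tag{2.5}
\]
Moreover $G_r'(y)=-h_1(r/y)$ with $h_1=h-\rho h'$, and
\[
\begin{aligned}
h&=\rho-\sum c_n\rho^{2n+3},& h_1&=\sum(2n+2)c_n\rho^{2n+3}&&(\rho<1),\\
h&=\sum c_n\rho^{-2n-1},& h_1&=\sum(2n+2)c_n\rho^{-2n-1}&&(\rho>1).
\end{aligned}\tag{2.6}
\]
In particular $0<h\le2/3$, $\rho h\le1$, and $G$ is strictly decreasing on $(0,\infty)$. Define
\[
b=G(0)=\int_0^1f=\int r\,dF,\qquad \theta=\frac{G(1)}b,\qquad \mu=(1-\theta)b=\int h\,dF,\qquad g=\frac{G-G(1)}\mu.
\]
The function $\vartheta(r)=\sum c_nr^{2n+2}$ increases from $0$ to $1/2$ on $[0,1]$. Since $\theta b=\int r\vartheta\,dF$, we have $0<\theta\le1/2$. In this notation
\[
v=a\mu yg,\qquad\sigma=\mu(k+g+yg'),\qquad c_l=-ab\theta,\qquad c_w=-ab(\theta-\epsilon). \tag{2.7}
\]
The profile equation reads $aygf'=(k(1-g)+yg')f$. As in [8], it integrates to
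\[
f=\mathcal F[g]:=g^{1-\epsilon}\exp\Big(\epsilon\int_0^y\frac{1-g}{rg}\,dr\Big). \tag{2.8}
\]

\head{Lemma 2.3 (two scalar conditions).} Suppose that $f$ solves (2.8), $f'=O(y)$ at the origin, $g\in C^1(0,1]$, and $g'(1)<0$. Then
\[
\lim_{y\uparrow1}\frac{(1-y)|f'|}{f}=\frac{\sigma(1)}{v'(1)}=p,\qquad p=1-\epsilon-\frac{\epsilon}{|g'(1)|}. \tag{2.9}
\]
If $p>1/2$ and $\theta>\epsilon$, then $W$ satisfies (P1)--(P4).

\pf Formula (2.9) follows from (2.7) and the profile equation. If $1/2<p'<p$, it gives $|f'|\le C(1-y)^{p'-1}$, so $W\in H^1$. The other assertions are read off from (2.7). $\square$

\section{The endpoint lines and the essential growth bound}

Assume (P1)--(P3). Setting $W=\bar W+\varphi$ in (2.3) gives $\varphi_\tau=L\varphi+Q(\varphi)$, where
\[
L\varphi=-\bar v\varphi'+\bar\sigma\varphi+N\varphi,\qquad
N\varphi=\sigma\bar W-v\bar W',\qquad Q(\varphi)=-v\varphi'+\sigma\varphi.
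\]
Here $v,\sigma,m$ belong to $\varphi$. The domain of $L$ is $D=\{\varphi\in X:\bar v\varphi'\in X\}$.

\head{Proposition 3.1 (dissipativity modulo compact operators).} $L$ generates a strongly continuous group on $X$. Let $\lambda_0,\lambda_1$ be given by (1.2) for $\bar v$, and choose $\delta>0$ with $\max(\lambda_0,\lambda_1)<-2\delta$. For $\kappa$ large there is a compact operator $K$ on $X$ such that
\[
\langle L\varphi,\varphi\rangle\le-2\delta\|\varphi\|^2+\langle K\varphi,\varphi\rangle\qquad(\varphi\in D). \tag{3.1}
\]

\pf The profile equation gives $N\varphi=(\sigma-m\bar\sigma)\bar W$. Differentiate, and use $m'\bar\sigma\bar W=m'\bar v\bar W'=(v'-m\bar v')\bar W'$. The result is
\[
\frac{(N\varphi)'}y=-\bar WH\eta+\Big(\frac{\sigma-v'}y-m\frac{\bar\sigma-\bar v'}y\Big)\bar W'-m\frac{\bar W}y\bar U''.
\]
Since $\bar W',\bar U''\in L^2$, Lemma 2.1 shows that the last two terms are compact from $X$ to $L^2$. In particular $\bar\sigma+N$ is bounded on $X$.

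The flow of $\bar v$ consists of $C^1$ diffeomorphisms of $[0,1]$. Composition with them is a strongly continuous group on $X$, with generator $-\bar v\partial_y$ on $D$. Its bounded perturbation $L$ is therefore also a generator, and
\[
\frac{(L\varphi)'}y=-\bar v\eta'+\Big(\bar\sigma-\bar v'-\frac{\bar v}y\Big)\eta-\bar WH\eta+K_0\varphi. \tag{3.2}
\]
Here $K_0:X\to L^2$ is compact and includes the term $\bar U''\varphi/y$.

Pair (3.2) with $e^{-\kappa y}\eta$. For $\varphi\in D$ we have $\eta,\bar v\eta'\in L^2$, so $\bar v\eta^2$ has limits at both ends. They vanish because $1/\bar v$ is not integrable there. The first two terms thus contribute
\[
\int_0^1\Big(d-\frac\kappa2\bar v\Big)\eta^2e^{-\kappa y}\,dy,\qquad d=\bar\sigma-\frac{\bar v'}2-\frac{\bar v}y.
\]
The function $d$ is continuous, $d(0)=\lambda_0$ by (2.2), and $d(1)=\lambda_1$. By (P2), $d-\kappa\bar v/2\le-2\delta$ on $[0,1]$ once $\kappa$ is large.

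For the Hilbert term put $\chi=e^{-\kappa|y|}\bar W\in C_c(\R)$. Parity and $H^*=-H$ give
\[
\int_0^1\chi\,\eta H\eta\,dy=\frac14\int_\R\eta\,[\chi,H]\eta\,dy.
\]
The commutator is Hilbert--Schmidt for $\chi\in C_c^\infty$. By uniform approximation it is compact for $\chi\in C_c$. This proves (3.1). $\square$

\medskip
By (3.1), $\|e^{\tau(L-K)}\|\le e^{-2\delta\tau}$ for $\tau\ge0$. A compact perturbation of a generator preserves the essential growth bound. In any closed half-plane strictly to the right of that bound, the spectrum consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup splits accordingly [18, IV.2.11, IV.2.12, V.3.1]. This yields the following statement.

\head{Corollary 3.2 (finite-dimensional splitting).} The spectral projection $P$ of $L$ for $\{\operatorname{Re}\lambda\ge0\}$ has finite rank $n$. There are $\nu\in(0,\delta/2]$ and a Euclidean norm $|\cdot|$ on $PX$ such that
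\[
\|e^{\tau L}(I-P)\|\le Ce^{-2\nu\tau}\quad(\tau\ge0),\qquad (Lz,z)\ge-\tfrac\nu2|z|^2\quad(z\in PX).
\]

\section{Smooth data attracted by a fixed profile}

Fix a real $\lambda_*$ in the resolvent set and put $R=(\lambda_*-L)^{-1}$. The nonlinearity loses a derivative, but only along $\bar v\partial_y$, and $R$ recovers it.

\head{Lemma 4.1 (nonlinear estimates).} For $\varphi\in D$ one has $Q(\varphi)\in X$ and
\[
|\langle Q(\varphi),\varphi\rangle|\le C\|\varphi\|^3,\qquad\|RQ(\varphi)\|\le C\|\varphi\|^2,\qquad
|\langle K\varphi,\varphi\rangle|\le\tfrac\delta2\|\varphi\|^2+C\|R\varphi\|^2.
\]

\pf Since $v=m\bar v$, Lemma 2.1 gives $Q(\varphi)\in X$. We have
\[
Q(\varphi)'/y=-v\eta'+(\sigma-v'-v/y)\eta+U''\varphi/y,
\]
and one integration by parts gives the first estimate.

Next, $m\varphi\in D$ and
\[
Q(\varphi)=-\bar v(m\varphi)'+(v'-m\bar v'+\sigma)\varphi.
\]
Both $m\varphi$ and the last term are $O(\|\varphi\|^2)$ in $X$. The operator $R(-\bar v\partial_y)=R(L-\bar\sigma-N)$ is bounded for the norm of $X$. This gives the second estimate.

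If the third failed, there would be unit vectors $\varphi_j$ with $R\varphi_j\to0$ and $\|K\varphi_j\|\ge\delta/2$. Since $R$ is injective, they tend weakly to zero. This contradicts the compactness of $K$. $\square$

\head{Theorem 4.2 (finite-codimension attraction).} Assume (P1)--(P4). There are $\phi_1,\dots,\phi_n\in C_c^\infty(0,1)$ and $\varepsilon_0,C>0$ with the following property. Let $W^0\in C^\infty(\R)$ be odd and supported in $[-1,1]$, with $W^0-\bar W\in X$ and $\|W^0-\bar W\|\le\varepsilon$, where $0<\varepsilon\le\varepsilon_0$. Then for some $\alpha\in\R^n$ with $|\alpha|\le C\varepsilon$, the solution of (1.1) with datum $w_0=-W^0-\sum\alpha_j\phi_j$ satisfies
\[
\|W(\tau)-\bar W\|\le C\varepsilon e^{-\nu\tau}\qquad(\tau\ge0).
\]
Its lifespan $T$ is finite, and for some $\ell_*>0$, as $t\uparrow T$,
\[
\ell(t)\sim\ell_*(T-t)^{-\bar c_l/\bar c_w},\qquad
(T-t)\,w(\ell(t)\,\cdot\,,t)\to-\bar W/|\bar c_w|\quad\text{in }H^1(\R). \tag{4.1}
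\]

\pf By density, choose $\phi_j\in C_c^\infty(0,1)$ so that the $PR\phi_j$ form a basis of $PX$. For $\zeta\in PX$ with $|\zeta|\le\varepsilon$, define $\alpha$ by $PR\varphi(0)=\zeta$, where $\varphi=W-\bar W$. Then $|\alpha|+\|\varphi(0)\|\le C\varepsilon$.

The rescaled solution $W$ is smooth, is supported in $[-1,1]$, and has slope $\pi/2$ at the origin. Hence $\varphi$ is $C^1$ in $\tau$ and continuous in $\zeta$, with values in $X$. It lies in $D$, because $\bar v\varphi'=\bar vW'-\bar\sigma\bar W$ vanishes at both ends and
\[
(\bar v\varphi')'=\bar v'\varphi'+(\bar v'-\bar\sigma)\bar W'+\bar vW''-\bar U''\bar W\in yL^2.
\]
By (2.3) and Section 2.1, the solution continues in $\tau$ as long as $\|\varphi\|$ stays bounded.

Put $z=R\varphi$, so that $z_\tau=Lz+RQ(\varphi)$. Suppose that on some interval $[0,\tau_1]$
\[
|Pz|\le\varepsilon e^{-\nu\tau},\qquad\|\varphi\|\le M\varepsilon e^{-\nu\tau}. \tag{4.2}
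\]
Constants below do not depend on $M$, provided $\varepsilon$ is small in terms of $M$. Duhamel's formula for $(I-P)z$ gives $\|z\|\le C\varepsilon e^{-\nu\tau}$. Then (3.1) and Lemma 4.1 give
\[
\tfrac d{d\tau}\|\varphi\|^2\le-2\delta\|\varphi\|^2+C\varepsilon^2e^{-2\nu\tau},
\]
so $\|\varphi\|\le C_1\varepsilon e^{-\nu\tau}$. With $M=2C_1$, the second bound in (4.2) holds as long as the first does.

When the first bound is an equality,
\[
\tfrac12\tfrac d{d\tau}\bigl(e^{2\nu\tau}|Pz|^2\bigr)\ge\tfrac\nu2\varepsilon^2-CM^2\varepsilon^3>0.
\]
Suppose that every $\zeta$ had a finite exit time $\tau_*$ from (4.2). By this transversality, $\tau_*$ would be continuous and would vanish for $|\zeta|=\varepsilon$. The map $\zeta\mapsto e^{\nu\tau_*}Pz(\tau_*)$ would retract a ball onto its boundary, which is impossible. So (4.2) holds for all $\tau$ for some $\zeta$. If $n=0$, no selection is needed.

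For this solution, $c_l$ and $c_w$ converge exponentially to $\bar c_l$ and $\bar c_w$. By (2.3), $Ae^{\bar c_w\tau}$ and $\ell e^{\bar c_l\tau}$ have positive limits. By (P4), $T=\int_0^\infty A^{-1}d\tau$ is finite and $(T-t)A\to1/|\bar c_w|$. This proves (4.1). In particular $\|w(t)\|_\infty\to\infty$, so $T$ is the lifespan. $\square$

\section{Profiles for $1\le a\le5/4$: continuation from the linear anchor}

In this section $0\le k\le1/4$ and $0\le\epsilon\le1/5$.

\subsection{The compact map}

The unknown is $\gamma=-g'/y$, taken in $\mathcal A=\{\gamma\in C[0,1]:\int_0^1y\gamma\,dy=1\}$. Given $\gamma\in\mathcal A$, put
\[
g(y)=\int_y^1r\gamma\,dr,\qquad\psi=\gamma-k\,\frac{1-g}{y^2}\in C[0,1].
\]
Suppose $\psi>0$ on $[0,1]$. Then $(y^{-k}(1-g))'=y^{1-k}\psi>0$, so $g\le1$ and $\gamma\ge\psi>0$. The function $f=\mathcal F[g]$ satisfies
\[
f\ge g,\qquad j:=-\frac{f'}y=\frac{f\psi}{ag}>0. \tag{5.1}
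\]
If $\psi\ge\delta_0>0$ and $\|\gamma\|_\infty\le M$, then $g$ is comparable to $1-y$. By (5.1),
\[
f\le C(1-y)^c,\qquad j\le C(1-y)^{c-1}, \tag{5.2}
\]
with $c,C>0$ depending only on $\delta_0$ and $M$. Compute $G$ and $\mu$ from this $f$, and define
\[
\mathcal R_a\gamma=-\frac{G'}{\mu y}=\frac1\mu\mathcal Jj\in\mathcal A,\qquad
\mathcal Jj(y)=\int_0^1\frac ry\,h_1\Big(\frac ry\Big)j(r)\,dr.
\]
Fixed points of $\mathcal R_a$ solve (2.8).

By (2.6), the kernel of $\mathcal J$ is positive and at most $C(1+|\log|y-r||)$. For each $r>0$ it is continuous in $y\ne r$, with value $2/3$ at $y=0$. Thus, for $1<m<\infty$, the operator $\mathcal J$ is bounded from $L^1$ to $L^m$ and compact from $L^m$ to $C[0,1]$. Also $\mu\ge b/2\ge\frac12\int_0^1g$. By (5.2) and dominated convergence, $(a,\gamma)\mapsto\mathcal R_a\gamma$ is continuous and compact on each set $\{\psi\ge\delta_0,\ \|\gamma\|_\infty\le M\}$.

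\subsection{A priori bounds}

In Lemmas 5.1--5.4, $\gamma$ is a fixed point of $\mathcal R_a$ with $\psi>0$ on $[0,1]$.

\head{Lemma 5.1 (the expansion rate).} $\theta\ge\theta_0:=0.133+\epsilon/2$. In particular $\theta>\epsilon$.

\pf The profile equation is $(c_l+aG)(yf)'=(c_w+U')f$. Symmetrizing the kernel in
\[
U'(y)=\mathrm{p.v.}\!\int_0^1\frac{r^2f(r)}{r^2-y^2}\,dr
\]
gives $\int_0^1U'f=b^2/2$. Integrate the equation over $(0,1)$, and use $yG'=U'-G$ and (2.7). This yields
\[
\int_0^1Gf=b^2\Big(1+\frac\epsilon2-\theta\Big). \tag{5.3}
\]

The left side equals $\iint I(r,r')\,dF(r)\,dF(r')$, where $I(r,r')=\int_0^{r'}G_r$. By (2.4) and (2.6), $\int_0^\infty G_r=\pi^2r^2/8$. Hence, for $\rho=r/r'\le1$,
\[
\frac{I(r,r')}{rr'}=\frac{\pi^2}8\rho-\sum\frac{c_n\rho^{2n+2}}{2n+1},\qquad
\frac{I(r',r)}{rr'}=1-\sum\frac{c_n\rho^{2n+2}}{2n+3}. \tag{5.4}
\]
Their sum $S(\rho)$ is concave, and (2.4) gives $S'(1)=0$ and $S(1)=\frac12+\frac{\pi^2}8$. So $\int_0^1Gf\le\frac12S(1)b^2$. With (5.3), this gives $\theta\ge\frac34-\frac{\pi^2}{16}+\frac\epsilon2>\theta_0$. $\square$

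\head{Lemma 5.2 (no concentration at the origin).} $b>3/8$.

\pf Since $f\ge g$, we have $\mu b\ge\int_0^1(G-G(1))\,dy=\int E\,dF$, where by (5.4)
\[
E(r)=I(r,1)-G_r(1)=\frac{\pi^2}8r^2-\sum\frac{2n+2}{2n+1}c_nr^{2n+3}.
\]
Put $z(r)=h(r)+\frac23r$ and $\Theta_b=E-bz+\frac23b^2$. Because $\int z\,dF=\mu+\frac23b$, we get $\int\Theta_b\,dF\le0$. It suffices to show that $\Theta_b>0$ on $(0,1]$ whenever $b\le3/8$.

Let $r\le1/3$. By (2.4), $E\ge1.233r^2-\frac23r^3-0.21r^5$. Also $0<z\le\frac53r-\frac13r^3$. Minimizing over $b$ gives
\[
\Theta_b\ge E-\tfrac38z^2\ge r^2\bigl(0.191-\tfrac23r+\tfrac5{12}r^2-0.21r^3-\tfrac1{24}r^4\bigr).
\]
The bracket decreases on $[0,1/3]$ and exceeds $0.006$ at $1/3$.

Let $r\ge1/3$. Then $z\ge\frac53r-\frac12r^3>\frac12$, so $\Theta_b$ decreases in $b$ on $[0,3/8]$. By (2.4) again,
\[
\Theta_b\ge\Theta_{3/8}\ge Z(r):=\tfrac3{32}-\tfrac58r+1.233r^2-\tfrac{13}{24}r^3-0.14r^5.
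\]
One has $Z(1/3)>0.001$, $Z'(1/3)>0.007$, and $Z(1)>0.02$. Since $Z'$ is concave, it changes sign at most once on $[1/3,1]$, from positive to negative. Thus $Z$ takes its minimum at an endpoint and is positive. $\square$

\head{Lemma 5.3 (uniform bounds).} $\psi\ge5\cdot10^{-4}$, and $\|\gamma\|_\infty\le M_0$ for an absolute constant $M_0$.

\pf With $h_2=h_1-kh$, formula (2.5) gives $\mu\psi(y)=\int y^{-1}h_2(r/y)\,dF(r)$. By (2.6),
\[
h_2(\rho)\ge\rho\bigl[(2+k)\vartheta(\rho)-k\bigr]\quad(\rho<1),\qquad h_2(\rho)\ge\frac{2-k}{3\rho}\quad(\rho>1).
\]
Write $y^{-1}=\rho/r$ with $\rho=r/y\ge r$. Since $\vartheta$ is increasing and at most $1/2$, both cases give
\[
y^{-1}h_2(r/y)_+\ge\tfrac23r\bigl[(2+k)\vartheta(r)-k\bigr].
\]
So the positive part of $h_2$ contributes at least $\frac23b[(2+k)\theta-k]$.

The negative part is at most $(k\rho-\frac{2+k}3\rho^3)_+$. The least nonincreasing majorant of this function has integral $k^2/(2+k)$ over $(0,\infty)$. By (5.1) and $h\le2/3$, we have $F(r)\le1-g(r)\le2r/(3\mu)$. The layer-cake formula therefore bounds the negative contribution by $\frac2{3\mu}\cdot\frac{k^2}{2+k}$. Hence
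\[
\mu^2\psi\ge\frac23\Big[b^2(1-\theta)\bigl((2+k)\theta-k\bigr)-\frac{k^2}{2+k}\Big].
\]
The product $(1-\theta)((2+k)\theta-k)$ increases for $\theta\le1/2$. Moreover,
\[
1-\theta_0\ge0.767,\qquad (2+k)\theta_0-k=0.266+0.133k-\frac{k^2}{2+2k}\ge0.266.
\]
The bracket is thus at least $\frac9{64}(0.767)(0.266)-\frac1{36}>9\cdot10^{-4}$. As $\mu\le1$, the first claim follows.

For the second claim, all constants are absolute. We have $\mu\ge3/16$ and
\[
\|j\|_1=1+\int_0^1\frac F{y^2}\,dy\le1+\int_0^1\frac{1-g}{y^2}\,dy\le1+\frac1\mu\int_0^\infty\frac{h(\rho)}\rho\,d\rho\le C.
\]
So $\gamma$ is bounded in each $L^m$ with $m<\infty$, and $g\le C(1-y)^{1/2}$. Since $\rho h\le1$, we also have $(1-g)/y^2\le\|j\|_1/\mu$. The lower bound on $\psi$ then gives $\gamma\le C\psi$ and $g\ge c(1-y)$. By (5.1), $f\le g^{c'}$ for some $c'>0$, and so $j\le C\gamma\,(1-y)^{c'/2-1}$. H\"older's inequality bounds $j$ in a fixed $L^m$ with $m>1$. Hence $\gamma=\mathcal Jj/\mu$ is bounded in $C[0,1]$. $\square$

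\head{Lemma 5.4 (the edge exponent).} $p>1/2$.

\pf For $r<1$,
\[
h_1(r)/r-2\vartheta(r)\ge\tfrac2{15}r^4+\tfrac4{35}r^6+\tfrac2{21}r^8\ge\bigl(\tfrac13r^2+\tfrac16r^4\bigr)^2\ge\vartheta(r)^2.
\]
Apply Jensen's inequality for the probability measure $r\,dF/b$ to $\mu|g'(1)|=\int h_1\,dF$. It gives $|g'(1)|\ge(2\theta+\theta^2)/(1-\theta)$. By (2.9), it is enough to prove
\[
\epsilon<Y(\theta):=\frac{2\theta+\theta^2}{2(1+\theta+\theta^2)}.
\]
On $[0,1/2]$ one has $0<Y'\le1$, and $Y(0.233)>0.202$. Therefore
\[
Y(\theta)\ge Y(\theta_0)\ge Y(0.233)-\tfrac12\bigl(\tfrac15-\epsilon\bigr)>\epsilon.\qquad\square
\]

\subsection{The anchor and the continuation}

\noindent\emph{Proof of Proposition 2.2 for $1\le a\le5/4$.} Consider the bounded, relatively open set
\[
\mathcal O=\{(a,\gamma)\in[1,5/4]\times\mathcal A:\ \min\psi>10^{-4},\ \|\gamma\|_\infty<M_0+1\}.
\]
By Lemma 5.3 its relative boundary contains no fixed point. The Leray--Schauder degree of $I-\mathcal R_a$ on the slice $\mathcal O_a$ is therefore independent of $a$.

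At $a=1$ we have $f=g$ and $j=\psi=\gamma$, so $\mathcal R_1\gamma=\mathcal J\gamma/\int_0^1y\mathcal J\gamma\,dy$. The operator $\mathcal J$ is compact and strongly positive on $C[0,1]$. By the Krein--Rutman theorem [19, Section 19], it has exactly one positive eigenfunction $\gamma_1\in\mathcal A$. Its eigenvalue $\mu_1$ is algebraically simple and exceeds the modulus of every other spectral point.

Lemma 5.3 places $\gamma_1$ in $\mathcal O_1$. The derivative of $\mathcal R_1$ at $\gamma_1$ is similar to the operator induced by $\mathcal J/\mu_1$ on $C[0,1]/\R\gamma_1$. Its spectral radius is less than one, so the degree is $1$.

Thus each $\mathcal R_a$ has a fixed point in $\mathcal O_a$. Lemmas 5.1, 5.4, and 2.3 finish the proof. $\square$

\section{Profiles for $5/4<a<3/2$: an invariant class of Pick type}

\subsection{The class}

Let $\Pi=\mathbb C\setminus[1,\infty)$. For real $\xi\in L^\infty(1,\infty)$ define
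\[
E_\xi(s)=\exp\Big(-\int_1^\infty\xi(t)\Big(\frac1{t-s}-\frac1t\Big)dt\Big),\qquad s\in\Pi.
\]
A constant $\xi=c$ gives $(1-s)^c$. Let $\mathcal P[\alpha,\beta]=\{E_\xi:\alpha\le\xi\le\beta\}$.

The set $\{\alpha\le\xi\le\beta\}$ is convex, and it is compact and metrizable in the weak-$*$ topology. The map $\xi\mapsto E_\xi$ is injective by Stieltjes inversion. On this set, weak-$*$ convergence of $\xi$ is therefore equivalent to pointwise convergence of $E_\xi$ on $[0,1)$, and to locally uniform convergence on $\Pi$.

We use two forms of the Nevanlinna representation [20, Chapter II]. Let $\Phi$ be holomorphic on $\Pi$ and positive on $(-\infty,1)$, with $\Phi(0)=1$.
\begin{enumerate}
\item[(N1)] If $\Phi\ne0$ and $-\pi\beta\le\arg\Phi\le0$ in the upper half-plane, where $\beta\le1$, then $\Phi\in\mathcal P[0,\beta]$.
\item[(N2)] If $\operatorname{Im}\Phi\ge0$ in the upper half-plane and $\Phi(1-)<\infty$, then
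\[
\Phi(s)=1+\int_{(1,\infty)}\frac{s(t-1)}{t-s}\,d\varrho(t)
\]
for a nonnegative measure $\varrho$ of mass $\Phi(1-)-1$.
\end{enumerate}
There is no linear term in (N2) because $\Phi$ is positive on the negative axis.

Set
\[
q=\frac1{2\epsilon}-1=\frac{2-a}{2(a-1)}\in\Big(\frac12,\frac32\Big),\qquad \mathcal K=\{\xi:\tfrac12\le\xi\le q\}.
\]
For $\xi\in\mathcal K$ let $f(y)=E_\xi(y^2)$. This function is decreasing, with $f\le(1-y^2)^{1/2}$ and $|f'|\le2qyf/(1-y^2)$. So $W=\frac\pi2yf$ is H\"older continuous on $\R$, and $U'$ is continuous. Compute $G,b,\theta,\mu,g$ from $f$ as in Section 2.4, and define $\Gamma$ by
\[
g(y)=(1-y^2)\,\Gamma(y^2).
\]
Then $\Gamma(0)=1$ and $\Gamma(1-)=|g'(1)|/2$.

\subsection{Invariance}

\head{Lemma 6.1 (comparison with a pure power).} For $\xi\in\mathcal K$ one has $\theta\ge\epsilon$ and $|g'(1)|\ge1/q$. Both are equalities if $\xi=q$ almost everywhere, and both are strict otherwise.

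\pf The numbers $\theta$ and $-U'(1)/b$ are the averages, for the probability measure $f\,dr/b$, of the increasing functions
\[
\frac r2\log\frac{1+r}{1-r}\qquad\text{and}\qquad\frac{r^2}{1-r^2}.
\]
For $f=(1-r^2)^q$, integration by parts gives the values $1/(2q+2)=\epsilon$ and $1/(2q)$. For any other $\xi\in\mathcal K$, the ratio $f/(1-r^2)^q=E_{\xi-q}(r^2)$ is strictly increasing. Chebyshev's integral inequality then makes both averages strictly larger. Finally, $G'(1)=U'(1)-U(1)$ gives
\[
|g'(1)|=\frac{\theta-U'(1)/b}{1-\theta}.
\]
This increases with both averages and equals $1/q$ for the pure power. $\square$

\head{Lemma 6.2 (the velocity law lowers the exponent by one half).} For $\xi\in\mathcal K$ one has $\Gamma\in\mathcal P[0,q-\frac12]$.

\pf First assume that $\xi$ is smooth, and constant near $1$ and near infinity. Then $E_\xi$ is continuous on the closed upper half-plane, $|E_\xi(s)|\le C(1+|s|)^q$, and $\arg E_\xi(t+i0)=-\pi\xi(t)$ for $t>1$. Put
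\[
\widetilde W(z)=\frac\pi2zE_\xi(z^2),\qquad\mathcal C(z)=\frac1\pi\int_{-1}^1\frac{W(r)}{r-z}\,dr.
\]
The function $\mathcal C$ is bounded and continuous on the closed upper half-plane, with boundary values $U'+iW$. Thus $\mathcal C-i\widetilde W$ equals $U'$ on $(-1,1)$. By Schwarz reflection,
\[
\widetilde G(z)=\frac1z\int_0^z(\mathcal C-i\widetilde W)
\]
extends $G|_{(-1,1)}$ to an even holomorphic function on $\{z:z^2\in\Pi\}$.

It follows that $\Gamma(z^2)=(\widetilde G(z)-G(1))/(\mu(1-z^2))$ defines a holomorphic function on $\Pi$, real on $(-\infty,1)$. It is continuous on the closed upper half-plane, including $s=1$, because $\widetilde G'$ is continuous at $z=1$. At infinity it is $O(|s|^{q-1/2})$. For real $y>1$,
\[
\mu(y^2-1)\,\Gamma(y^2+i0)=G(1)-G(y)+\frac1y\int_1^y|\widetilde W(r+i0)|\,e^{-i\pi(\xi(r^2)-1/2)}\,dr. \tag{6.1}
\]
Here $G(y)$ is the function (2.5), so $G(1)-G(y)>0$. The sector
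\[
\Sigma=\{\rho e^{-i\alpha}:\rho\ge0,\ 0\le\alpha\le\pi(q-\tfrac12)\}
\]
is a convex cone because $q<3/2$. By (6.1), it contains the boundary values of $\Gamma$ on the cut.

The growth exponent $q-1/2$ is less than one, so the Phragm\'en--Lindel\"of principle applies to harmonic functions of this growth in the upper half-plane. It first gives $\operatorname{Im}\Gamma\le0$. Hence $\Gamma$ is nonincreasing on $(-\infty,1)$, and there $\Gamma\ge\Gamma(1-)>0$ by Lemma 6.1. Now $\operatorname{Im}(e^{i\pi(q-1/2)}\Gamma)\ge0$ on the whole real axis, and therefore in the half-plane.

So $\Gamma$ maps the upper half-plane into $\Sigma$. It has no zero there, by the open mapping theorem. Statement (N1) proves the claim.

A general $\xi\in\mathcal K$ is a weak-$*$ limit of functions $\xi_j\in\mathcal K$ of the kind just treated. Then $f_j\to f$ boundedly, so $\Gamma_j\to\Gamma$ pointwise on $[0,1)$. The class $\mathcal P[0,q-\frac12]$ is closed under such limits. $\square$

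\head{Lemma 6.3 (the transport step).} For $\xi\in\mathcal K$ one has $\mathcal F[g](y)=E_{\tilde\xi}(y^2)$ with $\tilde\xi\in\mathcal K$. The map $\xi\mapsto\tilde\xi$ is weak-$*$ continuous.

\pf By Lemma 6.2, $g(y)=E_{1+\zeta}(y^2)$ with $0\le\zeta\le q-\frac12$. Apply (N2) to $1/\Gamma$. By Lemma 6.1, the measure $\varrho$ has mass at most $2q-1$. Partial fractions give
\[
\frac1s\Big(\frac1{(1-s)\Gamma(s)}-1\Big)=\frac1{1-s}+\int\Big(\frac1{1-s}-\frac1{t-s}\Big)d\varrho(t).
\]
Integrating from $0$ to $y^2$, we get
\[
2\int_0^y\frac{1-g}{rg}\,dr=-\log E_\beta(y^2),\qquad\beta(t)=1+\varrho((t,\infty))\in[1,2q].
\]
Hence $\mathcal F[g](y)=E_{\tilde\xi}(y^2)$ with $\tilde\xi=(1-\epsilon)(1+\zeta)-\frac\epsilon2\beta$. Since $\epsilon(q+1)=\frac12$,
\[
\tfrac12=1-\epsilon-\epsilon q\ \le\ \tilde\xi\ \le\ (1-\epsilon)\bigl(q+\tfrac12\bigr)-\tfrac\epsilon2=q.
\]

If $\xi_j\to\xi$ weak-$*$, then $\Gamma_j\to\Gamma$ pointwise on $[0,1)$ and thus locally uniformly on $\Pi$. So $\mathcal F[g_j]\to\mathcal F[g]$ pointwise on $[0,1)$, and $\tilde\xi_j\to\tilde\xi$. $\square$

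\subsection{The fixed point}

\noindent\emph{Proof of Proposition 2.2 for $5/4<a<3/2$.} By Lemma 6.3 and the Schauder--Tychonoff theorem, some $\xi\in\mathcal K$ satisfies $\tilde\xi=\xi$. The corresponding $f$ solves (2.8).

Suppose $\xi=q$ almost everywhere. Then the limit in (2.9) equals $q$. But $|g'(1)|=1/q$ gives $p=1/2$, which contradicts $q>1/2$. Both inequalities in Lemma 6.1 are therefore strict. Thus $\theta>\epsilon$ and $p>1-\epsilon-\epsilon q=1/2$, and Lemma 2.3 applies. $\square$

\section{Main theorem}

\head{Theorem 7.1 (blow-up below $3/2$ and signed-data regularity from $5/3$).}
\begin{enumerate}
\item Let $1\le a<3/2$. There are $\Lambda\ge1$ and an odd $\Omega\in H^1(\R)$, supported in $[-1,1]$ and negative on $(0,1)$, such that $(T-t)^{-1}\Omega((T-t)^\Lambda x)$ solves (1.1).
\item For the same $a$ there are odd data $w_0\in C_c^\infty(\R)$, supported in $[-1,1]$ and negative on $(0,1)$, whose solutions have finite lifespan $T$. The edge $\ell(t)$ of the support satisfies $\ell(t)\sim\ell_*(T-t)^{-\Lambda}$ for some $\ell_*>0$, and
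\[
(T-t)\,w(\ell(t)\,\cdot\,,t)\to\Omega\quad\text{in }H^1(\R).
\]
In particular $(T-t)\|w(t)\|_\infty\to\|\Omega\|_\infty>0$. These data belong to $\mathbb G$.
\item If $a\ge5/3$, every $w_0\in\mathbb G$ has a global smooth solution.
\end{enumerate}

\pf Take $\bar W$ from Proposition 2.2. Put $\Omega=-\bar W/|\bar c_w|$ and $\Lambda=\bar c_l/\bar c_w=\theta/(\theta-\epsilon)$. Item 1 is the stationary case of (2.3), up to a dilation of $x$.

For item 2, let $0\le\chi\le1$ be a cutoff in $C_c^\infty(0,1)$ that equals one away from the ends. Mollify $\chi\bar W$, add $(1-\chi)\frac\pi2y$ near the origin, and add a small positive multiple of $e^{-1/(y(1-y))}$. As in Lemma 2.1, this gives smooth odd functions $W^0$, positive on $(0,1)$, with $\|W^0-\bar W\|$ arbitrarily small. Apply Theorem 4.2.

The $\phi_j$ are fixed, and $\bar W$ is bounded below on their supports. So $w_0<0$ on $(0,1)$ when $\varepsilon$ is small. The sign of the kernel gives $Hw_0<0$ on $[1,\infty)$, so $w_0\in\mathbb G$.

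Item 3 is proved in Appendix A for $5/3\le a\le3$. For $a\ge2$ it is the theorem of [11] recalled in Section 1.1. $\square$

\head{Corollary 7.2 (all parameters below $3/2$).} For every real $a<3/2$, equation (1.1) has a solution with odd $C_c^\infty$ data that blows up in finite time.

\pf For $a\le1$ this is [9, Theorem 1.1]. Theorem 7.1 covers the rest. $\square$

\section{Discussion}

\noindent\textbf{Why the construction ends at $3/2$.} At $a=3/2$ we have $q=1/2$, and the class of Section 6 shrinks to the single function $f=\sqrt{1-y^2}$. The edge line then lies on the imaginary axis, and the amplitude rate vanishes. This agrees with the local transition from blow-up to decay found in [11]. The value $5/4$ only marks where the sector $\Sigma$ opens to a half-plane.

\head{Geometry of the singularity.} For $a>1$ one has $\Lambda>1$. The slope $w_x(0,t)$ therefore tends to zero, while $u_x(0,t)$ and $\|w\|_\infty$ grow like $(T-t)^{-1}$. For $5/4<a<3/2$, comparison with $(1-r^2)^{1/2}$ as in Lemma 6.1 gives $\theta\le1/3$, and so $\Lambda\ge a/(3-2a)$. The support thus grows much faster than the amplitude. This may be why blow-up was not seen in [10].

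\head{Remaining questions.} We prove stability only up to finitely many directions. Full stability is known at $a=1$ [6] and near $a=3/2$ [11], for the profiles constructed there. We do not prove that $n=0$ in Corollary 3.2, or that the profile is unique. If the critical value asked for in [11] exists for the class $\mathbb G$, it lies in $[3/2,5/3]$. We expect it to be $3/2$.

\appendix
\section{Global regularity in $\mathbb G$ for $5/3\le a\le3$}

Let $w$ be the solution with datum $w_0\in\mathbb G$, and suppose that its lifespan $T$ is finite. The sign of $w$ is preserved along trajectories, so $V=-w\ge0$ on $(0,\infty)$. Put
\[
M_\beta=\int_0^\infty Vx^{-\beta}\,dx\quad(0\le\beta<2),\qquad b(t)=u_x(0,t)=\frac2\pi M_1,\qquad B(t)=\int_0^tb.
\]
The next two lemmas contradict the continuation criterion of Section 2.1.

\head{Lemma A.1 (stretching at the origin).} $B$ is bounded on $[0,T)$.

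\pf Integration by parts gives
\[
M_\beta'=\int_0^\infty Vx^{-\beta}\Big[(1+a)u_x-a\beta\frac ux\Big]dx.
\]
For $\beta=0$, symmetrize the kernel and use $\frac1{x+r}\le\frac14(\frac1x+\frac1r)$. This gives
\[
M_0'=\frac{1+a}\pi\int_0^\infty\!\!\int_0^\infty\frac{V(x)V(r)}{x+r}\,dx\,dr\le\frac{1+a}4\,bM_0. \tag{A.1}
\]

Now let $1<\beta<2$. We have
\[
u_x-b=\frac2\pi\,\mathrm{p.v.}\!\int_0^\infty\frac{x^2V(r)}{r(r^2-x^2)}\,dr.
\]
This Mellin convolution multiplies $x^s$ by $-\cot(\pi s/2)$ when $0<\operatorname{Re}s<2$. For $u/x-b$ there is an additional factor $1/(1+s)$. Apply Plancherel's theorem on the line $s=s_0+i\xi$, where $s_0=(\beta-1)/2$. It expresses $(1+a-a\beta)bM_\beta-M_\beta'$ as the integral of a nonnegative density against
\[
\operatorname{Re}\Big[\cot\frac{\pi s}2\Big(1+a-\frac{a\beta}{1+s}\Big)\Big]
=\frac{\Big(1+a-\frac{a\beta(1+s_0)}{|1+s|^2}\Big)\sin\pi s_0+\frac{a\beta\,\xi\sinh\pi\xi}{|1+s|^2}}{\cosh\pi\xi-\cos\pi s_0}.
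\]
This is nonnegative, because $a\beta/(1+s_0)\le4a/3\le1+a$. Hence
\[
M_\beta'\le(1+a-a\beta)\,bM_\beta. \tag{A.2}
\]

Take $\beta=2-\varepsilon$ with $0<\varepsilon\le1/2$, so that $M_\beta(0)\le C/\varepsilon$. H\"older's inequality gives $M_1^\beta\le M_0^{\beta-1}M_\beta$. For $5/3\le a\le3$,
\[
(\beta-1)\frac{1+a}4+1+a-a\beta=\frac{5-3a}4+\frac{3a-1}4\,\varepsilon\le2\varepsilon.
\]
By (A.1) and (A.2), $b\le C\varepsilon^{-1}e^{2\varepsilon B}$ with $C$ independent of $\varepsilon$. At each time choose $\varepsilon=1/(2+B)$. Then $B'\le C(2+B)$, which proves the lemma. $\square$

\medskip
The second step is the Lagrangian convexity mechanism of [11]. The positivity behind it goes back to [16]. We include a proof.

\head{Lemma A.2 (one-point control).} If $B$ is bounded on $[0,T)$, so is $\|w\|_\infty$.

\pf Apply $H$ to (1.1) and use $2H(wHw)=(Hw)^2-w^2$. This gives
\[
(\partial_t+au\partial_x)u_x=\tfrac12(u_x^2-w^2)-a\mathcal N,\qquad\mathcal N=H(uw_x)-uHw_x.
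\]
Fix $x$ and let $\Delta(r)=(u(r)-u(x))/(r-x)$. It is smooth, with $\Delta^{(j)}=O(|r|^{-1-j})$ at infinity. Since $w=-Hu'$ and $u'=\Delta+(r-x)\Delta'$,
\[
\pi\mathcal N(x)=-\int\Delta\,w'=\int u'H\Delta'=\int\Delta H\Delta'+\frac1{2\pi}\Big(\int\Delta'\Big)^2\ge0.
\]

Let $\Psi(\alpha,t)$ be the flow of $au$, and put
\[
Y(\alpha,t)=\exp\Big(-\frac12\int_0^tu_x(\Psi(\alpha,t'),t')\,dt'\Big).
\]
Then $w(\Psi,t)=w_0/Y^2$ and
\[
Y_{tt}=\Big(\frac{w^2}4+\frac a2\mathcal N\Big)(\Psi,t)\;Y\ge\frac{w_0^2}{4Y^3}\ge0.
\]

We claim that $\inf_{t<T}Y(\alpha,t)>0$ for each $\alpha\ge0$. There are three cases.
\begin{itemize}
\item If $\alpha=0$, then $Y=e^{-B/2}$.
\item If $\alpha>0$ and $w_0(\alpha)=0$, the definition of $\mathbb G$ gives $Y_t(\alpha,0)\ge0$. Hence $Y\ge1$.
\item If $w_0(\alpha)\ne0$, then $Y_t^2+w_0^2/(4Y^2)$ is nonincreasing on the initial interval where $Y_t<0$. After that interval $Y$ is nondecreasing.
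\end{itemize}

Convexity also gives $Y_t\ge-C_0:=-\frac12\|Hw_0\|_\infty$. Given $\alpha$, choose $t_1<T$ with $Y(\alpha,t_1)>C_0(T-t_1)$. This strict inequality persists for nearby labels and bounds $Y$ from below for them on $[t_1,T)$. Continuity does the same on $[0,t_1]$. By compactness and symmetry, $Y$ is bounded below on $\operatorname{supp}w_0\times[0,T)$. Hence $w$ is bounded. $\square$

\section*{References}
\begingroup
\newcommand{\refitem}{\par\hangindent=2em\hangafter=1\noindent}

\refitem [1] P. Constantin, P. D. Lax, A. Majda. \emph{A simple one-dimensional model for the three-dimensional vorticity equation.} Comm. Pure Appl. Math. 38 (1985) 715--724.

\refitem [2] S. De Gregorio. \emph{On a one-dimensional model for the three-dimensional vorticity equation.} J. Stat. Phys. 59 (1990) 1251--1263.

\refitem [3] H. Okamoto, T. Sakajo, M. Wunsch. \emph{On a generalization of the Constantin--Lax--Majda equation.} Nonlinearity 21 (2008) 2447--2461.

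\refitem [4] A. Castro, D. C\'ordoba. \emph{Infinite energy solutions of the surface quasi-geostrophic equation.} Adv. Math. 225 (2010) 1820--1829.

\refitem [5] T. M. Elgindi, I.-J. Jeong. \emph{On the effects of advection and vortex stretching.} Arch. Ration. Mech. Anal. 235 (2020) 1763--1817.

\refitem [6] J. Chen, T. Y. Hou, D. Huang. \emph{On the finite time blowup of the De Gregorio model for the 3D Euler equations.} Comm. Pure Appl. Math. 74 (2021) 1282--1350.

\refitem [7] D. Huang, J. Tong, D. Wei. \emph{On self-similar finite-time blowups of the De Gregorio model on the real line.} Comm. Math. Phys. 402 (2023) 2791--2829.

\refitem [8] D. Huang, X. Qin, X. Wang, D. Wei. \emph{Self-similar finite-time blowups with smooth profiles of the generalized Constantin--Lax--Majda model.} Arch. Ration. Mech. Anal. 248 (2024), art. 22.

\refitem [9] D. Huang, X. Li. \emph{Asymptotically self-similar finite-time blowups of the generalized Constantin--Lax--Majda model and the 1D Hou--Luo model.} arXiv:2611.37084 (2026).

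\refitem [10] P. M. Lushnikov, D. A. Silantyev, M. Siegel. \emph{Collapse versus blow-up and global existence in the generalized Constantin--Lax--Majda equation.} J. Nonlinear Sci. 31 (2021), art. 82.

\refitem [11] T. Y. Hou, X. Qin, P. Song. \emph{Self-similar singularity and global regularity for the hyper-convective generalized Constantin--Lax--Majda equation.} arXiv:2611.36100 (2026).

\refitem [12] T. Y. Hou, X. Qin, P. Song. \emph{The periodic generalized Constantin--Lax--Majda equation II: global regularity and singularity formation.} arXiv:2611.36523 (2026).

\refitem [13] J. Xu. \emph{Edmunds--Evans essential spectra of the generalized Constantin--Lax--Majda linearization.} arXiv:2609.13220 (2026).

\refitem [14] F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel. \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations.} Invent. Math. 227 (2022) 247--413.

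\refitem [15] H. Epstein. \emph{New proofs of the existence of the Feigenbaum functions.} Comm. Math. Phys. 106 (1986) 395--426.

\refitem [16] M. Bauer, B. Kolev, S. C. Preston. \emph{Geometric investigations of a vorticity model equation.} J. Differential Equations 260 (2016) 478--516.

\refitem [17] J. Chen. \emph{On the regularity of the De Gregorio model for the 3D Euler equations.} J. Eur. Math. Soc. 27 (2025).

\refitem [18] K.-J. Engel, R. Nagel. \emph{One-Parameter Semigroups for Linear Evolution Equations.} Springer, 2000.

\refitem [19] K. Deimling. \emph{Nonlinear Functional Analysis.} Springer, 1985.

\refitem [20] W. F. Donoghue. \emph{Monotone Matrix Functions and Analytic Continuation.} Springer, 1974.

\par\endgroup
\end{document}
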